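\documentclass[11pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=cyan,linkcolor=blue]{hyperref}

\newcommand{\ep}{\epsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dvol}{{\rm dvol}}
\newcommand{\area}{{\rm area}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{Sharp scalar curvature bounds for open 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the simplicial volume of every complete Riemannian 3-manifold by the integral of $(S^-)^{3/2}$, where $S^-$ is the negative part of the scalar curvature, with the sharp constant. It follows that $\mb{R}^3$ is the only contractible 3-manifold with a complete metric of non-negative scalar curvature.
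\end{abstract}

\maketitle

\section{Introduction}

On a closed 3-manifold, the work of Perelman tells us exactly how much negative scalar curvature is forced by the topology. On an open 3-manifold the picture has remained incomplete, even for metrics with no negative scalar curvature at all. In this note we extend Perelman's bound to {\em all complete} metrics, with no assumption on the geometry or on the topology of the ends.

For a Riemannian 3-manifold $(M,g)$ with scalar curvature $S_g$ we set $S_g^-:=\max\{-S_g,0\}$ and
\[
\mc{V}(g):=\int_M\left(\frac{S_g^-}{6}\right)^{3/2}\dvol_g\in[0,\infty].
\]
This number is scale invariant. It vanishes when $S_g\ge0$, it is at most $\vol(M,g)$ when $S_g\ge-6$, and it is the volume when $g$ is hyperbolic.

\subsection*{Simplicial volume}
Denote by $\|M\|\in[0,\infty]$ Gromov's simplicial volume, defined with locally finite chains, and by $v_3$ the volume of the regular ideal tetrahedron. Our main result is the following.

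\begin{thmA}
\label{thm:main}
Let $(M,g)$ be a complete oriented Riemannian 3-manifold. Then
\[
v_3\|M\|\le\int_M\left(\frac{S_g^-}{6}\right)^{3/2}\dvol_g.
\]
If $0<\|M\|<\infty$, equality holds if and only if $g$ has constant negative sectional curvature and finite volume.
\end{thmA}

\begin{corA}
\label{cor:contractible}
Let $M$ be a contractible 3-manifold. If $M$ has a complete metric of non-negative scalar curvature, or just a complete metric with $\mc{V}(g)<\infty$, then $M$ is diffeomorphic to $\mb{R}^3$.
\end{corA}

Yau \cite[Problem 27]{Y82} asked for a classification of the complete 3-manifolds of positive scalar curvature. Whether a contractible one must be $\mb{R}^3$ is a well-known test case, and Corollary \ref{cor:contractible} settles it. The previous answers that we know of all need an extra hypothesis. Chang, Weinberger, and Yu \cite{CWY} assume that $S_g$ is uniformly positive, and Balacheff, Gil Moreno de Mora Sard\`a, and Sabourau \cite{BGS} allow a controlled quadratic decay. Wang \cite{W1,W2} treats the genus one manifolds, such as the Whitehead manifold, and those with trivial fundamental group at infinity. Chodosh, Lai, and Xu \cite{CLX} assume bounded geometry. Corollary \ref{cor:contractible} also strengthens a result of Bargagnati and Frigerio \cite{BF}, who characterized $\mb{R}^3$ by the existence of a complete metric of finite volume with {\em Ricci} curvature bounded from below. Their computation of the simplicial volume of contractible 3-manifolds is what turns Theorem \ref{thm:main} into the corollary.

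\begin{corA}
\label{cor:cusped}
Let $(M,g_0)$ be an oriented hyperbolic 3-manifold of finite volume. Every complete metric $g$ on $M$ with $S_g\ge-6$ satisfies $\vol(M,g)\ge\vol(M,g_0)$, with equality only if $g$ is isometric to $g_0$.
\end{corA}

For closed manifolds, the inequality of Theorem \ref{thm:main} comes from the computation of the sigma invariant \cite{Pe1,Pe2,And,KL}, and we use it as an input. A closed version in every dimension, proposed by Gromov and with a dimensional constant in place of the sharp one, was recently announced in \cite{OAI}. Agol, Storm, and Thurston \cite{AST} deal with minimal boundary, and McCormick \cite{McC} with renormalized volumes of asymptotically hyperbolic ends. The volume comparison on cusped manifolds was obtained with the Ricci flow by Jiang and Vargas Pallete \cite{JV}, who prove rigidity for metrics that are close to $g_0$ or asymptotically cusped. Corollary \ref{cor:cusped} needs no such condition.

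\subsection*{Ends}
Theorem \ref{thm:main} rests on a description of the ends. An {\em exhaustion} of $M$ is a sequence of compact connected 3-dimensional submanifolds $\Omega_j$ that cover $M$ and satisfy $\Omega_j\subset{\rm int}(\Omega_{j+1})$. Its {\em shells} are $P_j:=\Omega_j-{\rm int}(\Omega_{j-1})$ for $j\ge1$, where $\Omega_0=\emptyset$.

\begin{thmA}
\label{thm:ends}
Let $(M,g)$ be a complete oriented non-compact Riemannian 3-manifold with $\mc{V}(g)<\infty$. For every $\ep>0$ there is an exhaustion of $M$ such that each component of each $\partial\Omega_j$ is a sphere or a torus, and
\[
v_3\sum_{j\ge1}\|P_j,\partial P_j\|\le\mc{V}(g)+\ep.
\]
\end{thmA}

\begin{corA}
\label{cor:handlebody}
Let $M$ be the interior of a compact oriented 3-manifold with a boundary component of genus at least two. Then every complete metric on $M$ has $\mc{V}(g)=\infty$. In particular, an open handlebody of genus at least two has no complete metric of non-negative scalar curvature.
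\end{corA}

The last statement answers a question of Gromov \cite{G23}. It was proved under bounded geometry in \cite{CLX}, where an exhaustion by surfaces of low genus is produced with the inverse mean curvature flow.

Let us stress that Theorem \ref{thm:ends} is a necessary condition for $S_g\ge0$, and that we do not claim a full solution of Yau's classification problem. On the other hand, orientability is only a matter of convenience, as one can pass to the orientation cover.

\subsection*{On the proofs}
We borrow our starting point from Viaggi's work on drilling and filling \cite{V}. There, the sigma invariant is compared with the integral of $|S_g|^{3/2}$ for a metric that has been modified locally and closed up, so that the errors {\em add up} region by region. We apply this comparison to infinitely many shells at once. The problem is to find surfaces along which an arbitrary complete manifold can be cut and closed up at almost no cost.

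First we trade completeness for finite volume. We find a conformal metric $\hat g=\rho^2g$ with $S_{\hat g}\ge-6$ and volume at most $\mc{V}(g)+\ep$ (Lemma \ref{lem:conformal}). In this metric every compact set is enclosed by surfaces of tiny area. The factor $\rho$ solves a variant of the Yamabe equation, chosen so that the lower bound on $S_{\hat g}$ has a gradient term to spare. Conformal changes of this kind on open manifolds go back to Aviles and McOwen \cite{AM} and to Schoen and Yau \cite{SY}.

Then we construct $\Omega_j$ as one of Gromov's $\mu$-bubbles \cite{G23} for $\hat g$ (Proposition \ref{pro:bubble}). The spare term lets us use the completeness of $g$ to keep the bubble compact, as for the warped $\mu$-bubbles of Chodosh and Li \cite{CL} and Xu \cite{Xu}. No inner barrier is needed, because a bubble of tiny area cannot meet a given compact set. For the same reason it consists of spheres and tori.

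Finally, we close up each shell by doubling it, as in \cite{AST}. The outer boundary of a shell has the wrong sign of mean curvature. However, the minimizing property of the bubble gives a trace inequality that absorbs this term exactly.

\section{Preliminaries}
We collect here the results on the sigma invariant and on the simplicial volume that we need. Manifolds are smooth and oriented, and they are connected and without boundary unless we say otherwise. The mean curvature $H$ of a boundary is the divergence of the outer unit normal $\nu$, so it is positive for a Euclidean ball.

\subsection{The sigma invariant}

\begin{dfn}[Sigma invariant]
For a closed Riemannian 3-manifold $(N,g)$ set
\[
Y(N,[g]):=\inf_{\psi>0}\frac{\int_N\left(8|\nabla\psi|^2+S_g\psi^2\right)\dvol_g}{\left(\int_N\psi^6\,\dvol_g\right)^{1/3}}.
\]
The sigma invariant $\sigma(N)$ is the supremum of $Y(N,[g])$ over all metrics $g$ on $N$.
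\end{dfn}

By Perelman's work, $\sigma(N)$ is determined by the total volume of the hyperbolic pieces of $N$ whenever there is such a piece. This total volume is $v_3\|N\|$ by \cite{G82,Thu,Soma}.

\begin{thm}[{see \cite[Proposition 93.10]{KL} and \cite{And,AIL}}]
\label{thm:sigma}
If $N$ is a closed 3-manifold with $\|N\|>0$, then $\sigma(N)=-6\,(v_3\|N\|)^{2/3}$.
\end{thm}

\begin{pro}[{compare \cite[Proposition 2.2]{V}}]
\label{pro:closed}
Every closed Riemannian 3-manifold $(N,g)$ satisfies $v_3\|N\|\le\mc{V}(g)$.
\end{pro}

\begin{proof}
We can assume $\|N\|>0$. H\"older's inequality gives
\[
\int_NS_g\psi^2\,\dvol_g\ge-6\,\mc{V}(g)^{2/3}\left(\int_N\psi^6\,\dvol_g\right)^{1/3}.
\]
Hence $\sigma(N)\ge Y(N,[g])\ge-6\,\mc{V}(g)^{2/3}$, and we conclude by Theorem \ref{thm:sigma}.
\end{proof}

\subsection{Gluing along spheres and tori}

The simplicial volume $\|M\|$ is the infimum of the $\ell^1$-norms $|z|_1$ of the locally finite real singular cycles $z$ that represent the fundamental class. For a compact manifold $P$ with boundary, $\|P,\partial P\|$ is defined in the same way with relative cycles, and it is additive over the components of $P$. Spheres and tori have amenable fundamental groups, so the following facts apply to them.

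\begin{thm}[{see \cite{G82,BBFIPP} for (1) and (2), and \cite{MM} for (3)}]
\label{thm:amenable}
Let $P$ be a compact 3-manifold whose boundary is a union of spheres and tori.
\begin{enumerate}
\item The double $DP$ satisfies $\|DP\|=2\|P,\partial P\|$.
\item For every $\eta>0$ there is a relative fundamental cycle $z$ with $|z|_1\le\|P,\partial P\|+\eta$ and $|\partial z|_1\le\eta$.
\item If $\Sigma$ is a finite union of spheres and tori, there is $C\ge1$ such that every null-homologous 2-cycle $c$ in $\Sigma$ bounds a 3-chain in $\Sigma$ of norm at most $C|c|_1$.
\end{enumerate}
\end{thm}

In (1) the boundary is allowed to be compressible. Additivity holds because the gluing matches the kernels of the maps induced on fundamental groups by the two inclusions.

\begin{lem}
\label{lem:gluing}
If $M$ has an exhaustion whose boundaries are unions of spheres and tori, then $\|M\|\le\sum_j\|P_j,\partial P_j\|$.
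\end{lem}

\begin{proof}
Fix $\eta>0$. Let $C_j$ be the constant of Theorem \ref{thm:amenable} (3) for $\partial\Omega_j$, and set $C_0=1$. Choose relative fundamental cycles $z_j$ of $P_j$ with
\[
|z_j|_1\le\|P_j,\partial P_j\|+2^{-j}\eta\quad\text{and}\quad|\partial z_j|_1\le\frac{2^{-j}\eta}{\max\{C_{j-1},C_j\}}.
\]
The parts of $\partial z_j$ and $\partial z_{j+1}$ that lie on $\partial\Omega_j$ represent opposite fundamental classes. So their sum bounds a chain $w_j$ in $\partial\Omega_j$ with $|w_j|_1\le2^{1-j}\eta$. Then $\sum_j(z_j-w_j)$ is a locally finite fundamental cycle of $M$ of norm at most $\sum_j\|P_j,\partial P_j\|+3\eta$.
\end{proof}

\section{From complete metrics to finite volume}
\label{sec:conformal}

Throughout Sections \ref{sec:conformal} and \ref{sec:bubble}, $(M,g)$ is complete and non-compact, with $\mc{V}(g)<\infty$. By completeness, we can fix a smooth proper function $d:M\to[0,\infty)$ with $|\nabla d|_g\le1$. In the present section, gradients, Laplacians, and integrals refer to $g$.

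\begin{lem}
\label{lem:conformal}
For every $\ep>0$ there is a smooth function $\rho:M\to(0,\infty)$ such that the metric $\hat g:=\rho^2g$ has the following properties.
\begin{enumerate}
\item $S_{\hat g}\ge-6+q^2$, where $q:=|\nabla\rho|/\rho^2$.
\item $\vol(M,\hat g)=\int_M\rho^3\le\mc{V}(g)+\ep$.
\item $\int_M\rho|\nabla\rho|<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\tau\in(0,1)$. Choose a smooth function $p\ge S_g^-$ with $\int_M(p/6)^{3/2}\le\mc{V}(g)+\tau$. Choose also a non-zero smooth function $a$ of compact support with $0\le a\le\tau$ and $\int_Ma\le\tau$. We will set $\rho=u^{4/3}$, where $u>0$ solves
\begin{equation}
\label{eq:pde}
-\frac{16}{3}\Delta u+6u^{11/3}=pu+a.
\end{equation}

Let $D_n$ be an exhaustion of $M$ with ${\rm supp}(a)\subset{\rm int}(D_1)$. On $D_n$, the zero function is a subsolution of \eqref{eq:pde} and a large constant is a supersolution. Thus there is a solution $u_n\ge0$ on $D_n$ that vanishes on $\partial D_n$. It is not identically zero because $a$ is not, so it is positive in the interior by the strong maximum principle.

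Multiply \eqref{eq:pde} by $(u_n+s)^{1/3}-s^{1/3}$, integrate by parts, and let $s\to0^+$. By monotone convergence, the function $\rho_n:=u_n^{4/3}$ satisfies
\[
\int_{D_n}\frac{|\nabla\rho_n|^2}{\rho_n}+6\int_{D_n}\rho_n^3=\int_{D_n}p\rho_n+\int_{D_n}a\rho_n^{1/4}.
\]
Here we used $|\nabla\rho_n|^2/\rho_n=\frac{16}{9}u_n^{-2/3}|\nabla u_n|^2$. By Young's inequality, $p\rho_n\le4(p/6)^{3/2}+2\rho_n^3$. Moreover $a\rho_n^{1/4}\le a+\tau\rho_n^3$. Therefore
\begin{equation}
\label{eq:energy}
\int_{D_n}\frac{|\nabla\rho_n|^2}{\rho_n}+(4-\tau)\int_{D_n}\rho_n^3\le4\mc{V}(g)+5\tau.
\end{equation}

In particular, the $u_n$ are bounded in $L^4$. They satisfy the linear inequality $-\frac{16}{3}\Delta u_n\le pu_n+a$, so they are uniformly bounded on compact sets by \cite[Theorem 8.17]{GT}. By elliptic estimates, a subsequence converges locally in $C^2$ to a solution $u\ge0$ of \eqref{eq:pde} on $M$. As before $u$ is positive, hence smooth. By Fatou's lemma, $\rho=u^{4/3}$ satisfies \eqref{eq:energy} on all of $M$. This gives (2) when $\tau$ is small. It also gives (3), since
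\[
\int_M\rho|\nabla\rho|\le\left(\int_M\rho^3\right)^{1/2}\left(\int_M\frac{|\nabla\rho|^2}{\rho}\right)^{1/2}.
\]

It remains to check (1). The function $\phi:=\log\rho=\frac43\log u$ satisfies $\Delta\phi=\frac43\frac{\Delta u}{u}-\frac34|\nabla\phi|^2$. By the formula for a conformal change,
\begin{align*}
\rho^2S_{\hat g}&=S_g-4\Delta\phi-2|\nabla\phi|^2\\
&=S_g-\frac{16}{3}\frac{\Delta u}{u}+|\nabla\phi|^2\\
&=S_g+p+\frac{a}{u}-6\rho^2+|\nabla\phi|^2&&\text{by \eqref{eq:pde}}\\
&\ge-6\rho^2+\rho^2q^2&&\text{as $S_g+p\ge0$}.\qedhere
\end{align*}
\end{proof}

The metric $\hat g$ is usually not complete. What we gain is that its ends are thin.

\begin{lem}
\label{lem:thin}
For every compact set $K\subset M$ and every $\tau>0$ there is a compact smooth domain $F\supset K$, possibly disconnected, with $\area_{\hat g}(\partial F)<\tau$.
\end{lem}

\begin{proof}
Let $\theta:\mb{R}\to[0,1]$ be smooth, with $\theta=0$ on $(-\infty,1/2]$, $\theta=1$ on $[1,\infty)$, and $|\theta'|\le3$. For $t,r>0$ consider the compactly supported function
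\[
\varphi:=\theta\left(\frac{\rho}{t}\right)\theta\left(\frac32-\frac{d}{r}\right).
\]
It is equal to $1$ on $K$ when $t$ is small and $r$ is large. Its gradient is bounded by $3|\nabla\rho|/t+3/r$, where the first term only occurs on $\{\rho\le t\}$ and the second only on $\{\rho\ge t/2\}$. By the coarea formula,
\[
\int_0^1\area_{\hat g}(\{\varphi=s\})\,{\rm d}s=\int_M\rho^2|\nabla\varphi|\le3\int_{\{\rho\le t\}}\rho|\nabla\rho|+\frac{6}{rt}\int_M\rho^3.
\]
The first term tends to $0$ with $t$, by Lemma \ref{lem:conformal} (3) and dominated convergence. Once $t$ is fixed, the second tends to $0$ as $r\to\infty$. So we can take $F=\{\varphi\ge s\}$ for a suitable regular value $s\in(0,1)$.
\end{proof}

\section{From finite volume to tori}
\label{sec:bubble}

We keep the metric $\hat g=\rho^2g$ of Lemma \ref{lem:conformal}. In this section all geometric quantities refer to $\hat g$, unless they carry the subscript $g$, and we write $S=S_{\hat g}$. We begin with the function that will confine the bubble.

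\begin{lem}
\label{lem:barrier}
Fix $r,\delta>0$. For every large enough $R$ there is a smooth function $k_R:\{d<R\}\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item $k_R=0$ on $\{d\le r\}$, and $k_R\to\infty$ as $d\to R$.
\item $k_R\to0$ uniformly on compact subsets of $M$ as $R\to\infty$.
\item $S+\frac32k_R^2-2|\nabla k_R|\ge-6-\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a smooth function $\chi:M\to[0,1]$ with $\chi=0$ on $\{d\le r\}$ and $\chi=1$ on $\{d\ge r+1\}$. Define
\[
h:=\frac{4\chi}{R-d}\quad\text{and}\quad k_R:=\frac{h}{\rho}.
\]
Properties (1) and (2) are clear, since $d$ is proper. On $\{d>r+1\}$ we have $|\nabla h|_g\le h^2/4$. On the compact set $\{d\le r+1\}$ we have $|\nabla h|_g\to0$ uniformly as $R\to\infty$. Hence, for large $R$, the inequality $|\nabla h|_g\le h^2/4+\delta\rho^2/2$ holds everywhere. It follows that
\[
|\nabla k_R|\le\frac{|\nabla h|_g}{\rho^2}+\frac{h|\nabla\rho|_g}{\rho^3}\le\frac{k_R^2}{4}+\frac{\delta}{2}+k_Rq.
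\]
Together with Lemma \ref{lem:conformal} (1), this gives
\[
S+\frac32k_R^2-2|\nabla k_R|\ge-6-\delta+(q-k_R)^2.\qedhere
\]
\end{proof}

\begin{pro}
\label{pro:bubble}
Let $K\subset M$ be compact and let $\delta\in(0,1)$. There is a compact connected smooth domain $\Omega$ that contains $K$ in its interior and has the following properties.
\begin{enumerate}
\item The mean curvature of $\partial\Omega$ satisfies $H\le0$.
\item Every component of $\partial\Omega$ is a sphere or a torus.
\item Every smooth function $\psi$ on $\Omega$ satisfies
\[
2\int_{\partial\Omega}|H|\psi^2\le\int_{\Omega-K}\left(8|\nabla\psi|^2+(S+6+\delta)\psi^2\right).
\]
\end{enumerate}
\end{pro}

\begin{proof}
Choose a compact connected set $K'$ with non-empty interior that contains $K$, and a number $r$ with $K'\subset\{d<r\}$. Let $b$ be a non-zero smooth function supported in $K'$ with $0\le b\le1$. By the monotonicity formula there is $\tau_0>0$ with the following property: a closed surface that meets $K'$ and has $|H|\le1$ inside $\{d<r\}$ has area at least $\tau_0$. Fix
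\[
0<\tau<\min\left\{1,\tau_0,\int_Mb\right\}.
\]
Lemma \ref{lem:thin} provides a compact domain $F\supset K'$ with $\area(\partial F)<\tau/2$. Let $R$ be a regular value of $d$, so large that Lemma \ref{lem:barrier} applies, that $F\subset\{d<R\}$, and that $k:=k_R$ satisfies $\int_Fk<\tau/2$.

For a set $E$ of finite perimeter which is relatively compact in $\{d<R\}$, define
\[
\mc{A}(E):=\area(\partial E)+\int_E(k-b),
\]
where $\area(\partial E)$ stands for the perimeter. Let us show that $\mc{A}$ has a minimizer. Near $\{d=R\}$, the unit vector field $X=\nabla d/|\nabla d|$ has bounded divergence while $k$ blows up. So there is $s\in(r,R)$ such that $k+{\rm div}X>0$ on $\{s\le d<R\}$. By the divergence theorem,
\[
\mc{A}(E)-\mc{A}(E\cap\{d\le s\})\ge\int_{E\cap\{d>s\}}(k+{\rm div}X)\ge0.
\]
Thus it is enough to minimize among the subsets of the compact set $\{d\le s\}$, where a minimizer $\Omega$ exists by compactness and lower semicontinuity. In dimension three $\Omega$ is a compact smooth domain, and its boundary has mean curvature $H=b-k$ (see \cite{Mag}, or \cite{CL} for this setting).

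Next we locate $\Omega$. The inequality $\mc{A}(\Omega)\le\mc{A}(F)<\tau-\int_Mb$ can be rewritten as
\begin{equation}
\label{eq:small}
\area(\partial\Omega)+\int_\Omega k+\int_{M-\Omega}b<\tau.
\end{equation}
Inside $\{d<r\}$ we have $|H|=b\le1$. As $\tau<\tau_0$, the surface $\partial\Omega$ misses $K'$. As $\tau<\int_Mb$, the domain $\Omega$ meets $K'$. Since $K'$ is connected, it lies in the interior of $\Omega$. A component of $\Omega$ that does not contain $K'$ would have $\mc{A}>0$ and could be discarded, so $\Omega$ is connected. Finally, $b=0$ near $\partial\Omega$, so $H=-k\le0$. This proves (1).

We now prove (2). Let $\Sigma$ be a component of $\partial\Omega$, with second fundamental form $A$ and Gauss curvature $\kappa$. The second variation of $\mc{A}$ along the unit normal of $\Sigma$ is non-negative, that is,
\[
\int_\Sigma\left(\partial_\nu k-\Ric(\nu,\nu)-|A|^2\right)\ge0.
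\]
By the Gauss equation,
\[
2\left(\Ric(\nu,\nu)+|A|^2\right)=S-2\kappa+H^2+|A|^2\ge S-2\kappa+\frac32k^2.
\]
Using the Gauss--Bonnet theorem, Lemma \ref{lem:barrier} (3), and \eqref{eq:small}, we get
\[
4\pi\chi(\Sigma)\ge\int_\Sigma\left(S+\frac32k^2-2|\nabla k|\right)\ge-(6+\delta)\,\area(\Sigma)>-7.
\]
As $\Sigma$ is orientable and $\chi(\Sigma)>-2$, it is a sphere or a torus.

Lastly, we prove (3). The smooth function $\varphi:=k\psi^2\ge0$ vanishes on $K'$. For $t>0$, compare $\Omega$ with $\Omega\cap\{\varphi\le t\}$. Both sets contain the support of $b$, so for almost every $t$ minimality gives
\[
\area(\partial\Omega\cap\{\varphi>t\})+\int_{\Omega\cap\{\varphi>t\}}k\le\area(\Omega\cap\{\varphi=t\}).
\]
Integrating in $t$ and using the coarea formula, we obtain
\[
\int_{\partial\Omega}\varphi+\int_\Omega k\varphi\le\int_\Omega|\nabla\varphi|.
\]
Both $k$ and $\nabla k$ vanish on $K$, and $4k|\psi||\nabla\psi|\le\frac12k^2\psi^2+8|\nabla\psi|^2$. Therefore
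\begin{align*}
2\int_{\partial\Omega}k\psi^2&\le\int_{\Omega-K}\left(2|\nabla k|\psi^2+4k|\psi||\nabla\psi|-2k^2\psi^2\right)\\
&\le\int_{\Omega-K}\left(8|\nabla\psi|^2+\left(2|\nabla k|-\frac32k^2\right)\psi^2\right).
\end{align*}
Since $|H|=k$ on $\partial\Omega$, property (3) follows from Lemma \ref{lem:barrier} (3).
\end{proof}

\section{Metrics on shells}

The next proposition closes up a shell and compares it with the sigma invariant. The smoothing of the double is a simple instance of Miao's construction \cite{Miao}. We only need a local bound on the scalar curvature near the seam, because $\mc{V}$ is an integral.

\begin{pro}
\label{pro:shell}
Let $(P,g)$ be a compact Riemannian 3-manifold whose boundary is a non-empty union of spheres and tori, and let $\Lambda>0$. Suppose that every smooth function $\psi$ on $P$ satisfies
\[
Q(\psi):=\int_P\left(8|\nabla\psi|^2+S_g\psi^2\right)+2\int_{\partial P}H\psi^2\ge-\Lambda\int_P\psi^2.
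\]
Then $v_3\|P,\partial P\|\le(\Lambda/6)^{3/2}\,\vol(P,g)$.
\end{pro}

\begin{proof}
Let $\lambda\ge-\Lambda$ be the first eigenvalue of $Q$. It has a smooth eigenfunction $\psi$, positive up to the boundary, which solves
\[
-8\Delta\psi+S_g\psi=\lambda\psi\ \text{ on $P$},\qquad4\partial_\nu\psi+H\psi=0\ \text{ on $\partial P$}.
\]
The metric $g':=\psi^4g$ has scalar curvature $\lambda\psi^{-4}$ and volume form $\psi^6\dvol_g$. Its boundary has mean curvature $\psi^{-3}(4\partial_\nu\psi+H\psi)=0$. Thus $\partial P$ is minimal for $g'$, and
\[
\mc{V}(g')\le(\Lambda/6)^{3/2}\,\vol(P,g).
\]

In a collar of $\partial P$ write $g'={\rm d}t^2+g_t$ with $t\ge0$. Minimality means that $\tr_{g_t}\dot g_t=O(t)$. Near the seam of $DP$, the doubled metric is ${\rm d}t^2+g_{|t|}$. Let $\theta$ be a smooth function with $\theta(t)=|t|$ for $|t|\ge1$ and $0\le\theta\le1$ on $[-1,1]$. For small $s>0$ put $\theta_s(t):=s\theta(t/s)$, and let $G_s$ be the smooth metric on $DP$ obtained by replacing $g_{|t|}$ with $\gamma_t:=g_{\theta_s(t)}$. It differs from the doubled metric only on the strip $\{|t|\le s\}$, where
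\[
S_{G_s}=S_{\gamma_t}-\tr_{\gamma_t}\ddot\gamma_t+\frac34|\dot\gamma_t|^2-\frac14\left(\tr_{\gamma_t}\dot\gamma_t\right)^2.
\]
On the strip we have $\theta_s=O(s)$, $\theta_s'=O(1)$, and $\theta_s''=O(1/s)$. The second derivative $\theta_s''$ only appears multiplied by $\tr_{g_{\theta_s}}\dot g_{\theta_s}=O(s)$. So $S_{G_s}$ is bounded independently of $s$, while the strip has volume $O(s)$. Hence $\mc{V}(G_s)\to2\mc{V}(g')$ as $s\to0$. By Theorem \ref{thm:amenable} (1) and Proposition \ref{pro:closed},
\[
2v_3\|P,\partial P\|=v_3\|DP\|\le\lim_{s\to0}\mc{V}(G_s)=2\mc{V}(g').\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:ends}}

Let $\hat g$ be the metric given by Lemma \ref{lem:conformal} for $\ep/2$. All quantities below refer to $\hat g$. Choose $\delta\in(0,1)$ so small that
\[
\left(1+\frac{\delta}{6}\right)^{3/2}\left(\mc{V}(g)+\frac{\ep}{2}\right)\le\mc{V}(g)+\ep.
\]
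Starting from $\Omega_0=\emptyset$, let $\Omega_j$ be the domain that Proposition \ref{pro:bubble} associates to $\delta$ and to the compact set $K_j:=\Omega_{j-1}\cup\{d\le j\}$. These domains form an exhaustion of $M$, and their boundaries are unions of spheres and tori.

Let us check the hypothesis of Proposition \ref{pro:shell} on the shell $P_j$, whose boundary is $\partial\Omega_{j-1}\cup\partial\Omega_j$. Along $\partial\Omega_{j-1}$, the outer normal of $P_j$ is the inner normal of $\Omega_{j-1}$. By Proposition \ref{pro:bubble} (1), this part of $\partial P_j$ has $H\ge0$ and contributes a non-negative term to $Q$. For the other part, extend a given smooth function $\psi$ on $P_j$ to $\Omega_j$ and apply Proposition \ref{pro:bubble} (3). As $\Omega_j-K_j\subset P_j$ and $S+6+\delta>0$, we find
\[
Q(\psi)\ge\int_{P_j}\left(8|\nabla\psi|^2+S\psi^2\right)-2\int_{\partial\Omega_j}|H|\psi^2\ge-(6+\delta)\int_{P_j}\psi^2.
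\]
So Proposition \ref{pro:shell} applies to each component of $P_j$ with $\Lambda=6+\delta$. The shells have disjoint interiors, and adding up we obtain
\[
v_3\sum_{j\ge1}\|P_j,\partial P_j\|\le\left(1+\frac{\delta}{6}\right)^{3/2}\vol(M,\hat g)\le\mc{V}(g)+\ep.
\]
This proves Theorem \ref{thm:ends}.\qed

\begin{proof}[Proof of Corollary \ref{cor:handlebody}]
The manifold $M$ has an end $\Sigma\times[0,\infty)$ where $\Sigma$ is a closed surface of genus at least two. Suppose that $g$ is complete and $\mc{V}(g)<\infty$. Take a domain $\Omega_j$ from Theorem \ref{thm:ends} that contains $\Sigma\times\{0\}$ in its interior. The part of $\partial\Omega_j$ that lies in the end is homologous there to $\Sigma\times\{0\}$. So one of its components projects to $\Sigma$ with non-zero degree. This is impossible for a sphere or a torus.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We start with the inequality. If $M$ is closed, it is Proposition \ref{pro:closed}. If $\mc{V}(g)=\infty$, there is nothing to prove. In the remaining case, Lemma \ref{lem:gluing} and Theorem \ref{thm:ends} give
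\[
v_3\|M\|\le v_3\sum_{j\ge1}\|P_j,\partial P_j\|\le\mc{V}(g)+\ep
\]
for every $\ep>0$.

We turn to the equality case. A complete hyperbolic manifold of finite volume satisfies $v_3\|M\|=\vol(M)$ by \cite{G82,Thu}, and $\mc{V}$ is scale invariant. So equality holds for the metrics in the statement.

Conversely, assume that $0<\mc{V}(g)=v_3\|M\|<\infty$. Let $h$ be a smooth symmetric 2-tensor of compact support. For small $t$ the metric $g+th$ is complete, so $\mc{V}(g+th)$ has a minimum at $t=0$ by the first part. The function $x\mapsto(x^-)^{3/2}$ is of class $C^1$, so we can differentiate. Setting $f:=(S_g^-)^{1/2}$, we get
\[
\int_M\left(-\frac32f\dot S+\frac12f^3\,\tr_gh\right)\dvol_g=0,
\]
where $\dot S=-\Delta\tr_gh+{\rm div}\,{\rm div}\,h-\langle\Ric_g,h\rangle$. As $h$ is arbitrary, the continuous function $f$ satisfies
\begin{equation}
\label{eq:critical}
\nabla^2f-(\Delta f)g-f\,\Ric_g=\frac13f^3g
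\end{equation}
in the sense of distributions. Since $fS_g=-f^3$, the trace of \eqref{eq:critical} is $\Delta f=0$. Thus $f$ is a non-negative harmonic function, and it lies in $L^3$ because $\mc{V}(g)<\infty$. On a complete manifold such a function is constant, by a theorem of Yau \cite{Y76}. The constant is positive because $\mc{V}(g)>0$, and then the volume is finite. Now \eqref{eq:critical} reads $\Ric_g=-\frac13f^2g$. In dimension three this means that the sectional curvature is constant and negative. This proves Theorem \ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:contractible}]
Bargagnati and Frigerio \cite{BF} proved that a contractible 3-manifold which is not homeomorphic to $\mb{R}^3$ has infinite simplicial volume. By Theorem \ref{thm:main} we have $\|M\|<\infty$. So $M$ is homeomorphic to $\mb{R}^3$, and hence diffeomorphic to it, as smooth structures are unique in dimension three.
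\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cusped}]
We have $\vol(M,g)\ge\mc{V}(g)\ge v_3\|M\|=\vol(M,g_0)$. If the two volumes agree, the first inequality forces $S_g=-6$ and the second forces constant sectional curvature. So $g$ is a complete hyperbolic metric of finite volume, and it is isometric to $g_0$ by Mostow--Prasad rigidity.
\end{proof}

\end{document}
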